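\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\pd}{\partial}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Painlev\'e I, II and IV Tau-Functions]
{Explicit Formulas for Painlev\'e I, II and IV Tau-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the general formal tau-functions of Painlev\'e I, II and IV, and the rank two irregular conformal block, as explicit sums over Young diagrams.
\end{abstract}
\maketitle

\section{Introduction}

Gamayun, Iorgov and Lisovyy \cite{GIL1,GIL2} found that the general tau-functions of Painlev\'e VI, V and III are Fourier series whose terms are explicit sums over Young diagrams; see \cite{ILT,LNR} for proofs. These are expansions at a regular singular point. Painlev\'e I, II and IV have no such point, and finding combinatorial formulas for them has been an open problem. We give such formulas for all three equations.

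The expansions must be made at infinity. They still have the form of Fourier series, whose terms are Argyres--Douglas partition functions, and their first coefficients were computed in \cite{N1,BLMST}. The Fourier form was proved for Painlev\'e I by Iwaki \cite{Iw} and for Painlev\'e IV by Nagoya and Nakagawa \cite{NN}, with coefficients defined recursively. For Painlev\'e II see \cite{GG,ILTZ}. The closest work is Nagoya's: he conjectured a formula in skew Young diagrams for the rank one irregular block, which governs Painlev\'e V at infinity \cite{N2}, and recently gave a combinatorial formula for that block \cite{N3}. To our knowledge no such formula was known for the three blocks below.

For partitions $\mu\subset\lambda$ put
\begin{gather*}
d^{(r)}_{\lambda/\mu}=\det(h_{\lambda_i-\mu_j-i+j}),\qquad \text{where }\sum_k h_kz^k=e^{z^r/r},\\
(m)_{\lambda/\mu}=\prod_{(i,j)\in\lambda/\mu}(m+j-i),\qquad
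[m]_{\lambda/\mu}=(m)_{\lambda/\mu}\,d^{(1)}_{\lambda/\mu}.
\end{gather*}
We omit $\mu$ when it is empty. The characters of the symmetric groups give two families of integers,
\[
g_{\alpha\beta}=\sum_\pi\frac{(-2)^{\ell(\pi)}\chi^\alpha_\pi\chi^\beta_\pi}{z_\pi},\qquad
\Gamma_{\alpha\rho}=\sum_{\pi,\eta}\frac{2^{\ell(\pi)}\chi^\alpha_\pi\chi^\rho_{\pi\cup\eta\cup\eta}}{z_\pi z_\eta},
\]
where $\chi^\alpha_\pi=0$ unless $|\alpha|=|\pi|$. The block for Painlev\'e IV is
\begin{gather}
\cB_{IV}(m_1,m_2,m_3)=\sum_{\alpha,\beta}g_{\alpha\beta}U_\alpha V_\beta,\label{BIV}\\
U_\alpha=\sum_{\lambda\supset\alpha}(-1)^{|\lambda/\alpha|/2}(m_1)_\lambda[m_2]_\lambda\,d^{(2)}_{\lambda/\alpha}\,(-t)^{-|\lambda|},\notag\\
V_\beta=\sum_{\mu\supset\beta}(-b)_{\mu/\beta}[m_3]_\mu\,d^{(2)}_{\mu/\beta}\,t^{-|\mu|},\qquad b=m_1+m_2.\notag
\end{gather}
The block for Painlev\'e II, with $\zeta=8t^{3/2}$, is
\begin{gather}
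\cB_{II}(m_1,m_2)=\sum_{\alpha,\beta}g_{\alpha\beta}W_\alpha(m_1,m_2;\zeta)W_\beta(m_2,m_1;-\zeta),\label{BII}\\
W_\alpha(m_1,m_2;\zeta)=\sum_{\lambda\supset\sigma\supset\alpha}(m_1)_\lambda\,d^{(2)}_\lambda d^{(3)}_{\lambda/\sigma}\,[-2m_2]_{\sigma/\alpha}\,\zeta^{|\lambda/\sigma|/3-|\lambda|/2}.\notag
\end{gather}
The block for Painlev\'e I, with $\zeta=2(-24t)^{5/4}$, is
\begin{gather}
\cB_I(\nu)=\sum_{\alpha,\rho}\Gamma_{\alpha\rho}X_\alpha Y_\rho,\label{BI}\\
X_\alpha=\sum_{\substack{\lambda\supset\sigma\supset\beta\\ \beta\subset\alpha}}
2^{|\beta|}a_\lambda\,d^{(5)}_{\lambda/\sigma}\,[2\nu]_{\sigma/\beta}[0]_{\alpha/\beta}\Big(\frac{16}{\zeta}\Big)^{|\lambda|/3-|\lambda/\sigma|/5},\notag\\
Y_\rho=\sum_{\mu\supset\rho}(\nu)_\mu\,d^{(2)}_\mu\,s_{\mu/\rho}\big|_{p_k=\zeta q_k}\,\zeta^{-|\mu|/2}.\notag
\end{gather}
Here $q_1=q_2=0$ and $q_k=(-1)^{k+1}(k^5-k)/30$ for $k\ge3$. The $a_\lambda$ are the Schur coefficients of the Witten--Kontsevich tau-function, which Zhou \cite{Zh} found in closed form; see \eqref{zhou}.

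Each coefficient of each block is a finite sum, and is polynomial in the parameters. We prove that the Fourier series of these blocks solve the three equations (Theorem \ref{main}). We also prove that the Jack version of \eqref{BIV} is the rank two irregular Virasoro block with general central charge (Theorem \ref{jack}). All series are formal, and we make no claim about convergence. Painlev\'e II and IV each have a second type of expansion, along other rays \cite{BLMST}, which we do not treat.

Several ideas in the proof are known. Coulomb gas integrals for irregular blocks appear in \cite{GT,GG}. Their expansion in Schur or Jack averages, followed by interpolation in the numbers of variables, was used for regular blocks in \cite{IO,MMS}. Sums over filling numbers were identified with Hankel determinants in \cite{MM}, and instantons of the string equation with integrated vertex operators in \cite{FY}.

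Section 2 collects facts on symmetric functions, and Section 3 recalls the special tau-functions that we use. The theorems are stated in Section 4. Section 5 identifies the three sums with matrix averages, and Section 6 verifies the equations.

\section{Preliminaries on Symmetric Functions}

\subsection{Schur functions}
We use the notation of \cite{Mac}. Multiplication by $\exp(\sum_k c_kp_k/k)$ sends $s_\mu$ to $\sum_\lambda s_{\lambda/\mu}|_{p_k=c_k}\,s_\lambda$. In particular,
\begin{equation}\label{ribbon}
e^{\epsilon p_r/r}s_\mu=\sum_\lambda\epsilon^{|\lambda/\mu|/r}d^{(r)}_{\lambda/\mu}s_\lambda,
\end{equation}
and $d^{(r)}_{\lambda/\mu}=0$ unless $r$ divides $|\lambda/\mu|$. Expansion in power sums gives
\begin{align}
\prod_{i,j}(1-x_iy_j)^2&=\sum_{\alpha,\beta}g_{\alpha\beta}s_\alpha(x)s_\beta(y),\label{g}\\
s_\alpha(v,v)\prod_{i,j}(1-v_iv_j)^{-1}&=\sum_\rho\Gamma_{\alpha\rho}s_\rho(v),\label{Gamma}
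\end{align}
where $(v,v)$ contains each variable twice.

By the bialternant formula in $M$ variables, $\sum_i\pd_{y_i}$ acts on Schur functions by removing a box $(i,j)$ with weight $M+j-i$. Likewise $\sum_iv_i^2\pd_{v_i}+mp_1$ adds a box with weight $m+j-i$. The number of standard tableaux of shape $\lambda/\mu$ is $|\lambda/\mu|!\,d^{(1)}_{\lambda/\mu}$. Exponentiating the two operators therefore gives the binomial formulas
\begin{align}
s_\sigma(1+y_1,\dots,1+y_M)&=\sum_\beta[M]_{\sigma/\beta}s_\beta(y),\label{bin1}\\
\prod_i(1-v_i)^{-m}\,s_\beta\Big(\frac v{1-v}\Big)&=\sum_\alpha[m]_{\alpha/\beta}s_\alpha(v).\label{bin2}
\end{align}

\subsection{Jack polynomials}\label{sec:jack}
Let $\theta\in\mathbb C\setminus\mathbb Q_{\le0}$, and let $P_\lambda$ be the Jack polynomial with parameter $1/\theta$. The \emph{$\theta$-version} of \eqref{BIV} is the same formula with $b=m_1+m_2+\theta-1$ and with
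\begin{gather*}
(m)_{\lambda/\mu}=\prod_{(i,j)\in\lambda/\mu}\big(m+j-1-\theta(i-1)\big),\\
[m]_\lambda=(m)_\lambda\prod_{(i,j)\in\lambda}\big(\lambda_i-j+\theta(\lambda'_j-i+1)\big)^{-1},\\
e^{p_2/2}P_\mu=\sum_\lambda d^{(2)}_{\lambda/\mu}P_\lambda,\qquad
\prod_{i,j}(1-x_iy_j)^{2\theta}=\sum_{\alpha,\beta} g_{\alpha\beta}P_\alpha(x)P_\beta(y).
\end{gather*}
Thus $P_\lambda(1^N)=[\theta N]_\lambda$. We have $\theta=1$ except where $\theta$ is mentioned.

\subsection{Laguerre and Gaussian averages}
Let $\Delta(x)=\prod_{i<j}(x_i-x_j)$ and $\theta>0$. Write $\av{\cdot}^L_{N,a}$ and $\av{\cdot}^G_{N,\zeta}$ for the normalized averages in $N$ variables with respective densities
\[
|\Delta(u)|^{2\theta}\prod_iu_i^ae^{-u_i}\quad(u_i>0),\qquad
|\Delta(y)|^{2\theta}\prod_ie^{-\zeta y_i^2/2}.
\]
Power series are averaged term by term. We use the evaluations \cite{Ka,Oko}
\begin{align}
\av{P_\lambda}^L_{N,a}&=(\theta N)_\lambda\,[a+1+\theta(N-1)]_\lambda,\label{lag}\\
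\av{s_\lambda}^G_{N,\zeta}&=(N)_\lambda\,d^{(2)}_\lambda\,\zeta^{-|\lambda|/2}\qquad(\theta=1).\label{gue}
\end{align}
Formula \eqref{gue} also defines the average with $-\zeta$ in place of $\zeta$.

\section{Special Tau-Functions}

\subsection{Hankel determinants}
For $H=\frac{d}{dt}\log\tau$ we take the equations in the forms
\begin{gather}
H'''+6(H')^2+t=0,\label{PI}\\
(H'')^2+4(H')^3-4H'(tH'-H)=A^2,\label{PII}\\
(H'')^2-(tH'-H)^2+4H'(H'-A)(H'-B)=0.\label{PIV}
\end{gather}
The first says that $y=-H'$ solves $y''=6y^2+t$. The others are the $\sigma$-forms of Painlev\'e II and IV.

Let $D_N(f)=\det(f^{(i+j)})_{0\le i,j<N}$. The following classical solutions are due to Okamoto \cite{Ok}; see also \cite{Cl,CJ}. We have rescaled $t$.
\begin{itemize}
\item If $f''=tf$, then $\tau=D_N(f)$ solves \eqref{PII} with $A=N$.
\item If $f''=tf'+(a+1)f$, then $\tau=D_N(f)$ solves \eqref{PIV} with $A=N$, $B=N+a$.
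\end{itemize}
After clearing denominators these are polynomial identities in $t,f,f'$. Hence they also hold for formal solutions $f$.

\subsection{The Witten--Kontsevich tau-function}
Let
\[
Z(p;\hbar)=\sum_\lambda a_\lambda\hbar^{|\lambda|/3}s_\lambda
\]
be the Witten--Kontsevich tau-function \cite{Wi,Ko}. At $\hbar=1$ its usual times are $t_k=(2k-1)!!\,p_{2k+1}$. It depends only on the odd $p_k$.

By \cite[Theorem 4.1]{Zh}, where $\hbar=-\sqrt{-2}/4$, a partition $\lambda=(k_1,\dots,k_r\mid l_1,\dots,l_r)$ in Frobenius notation has $a_\lambda=\det(a_{(k_i|l_j)})$. The nonzero entries, for $m\ge1$ and $n\ge0$, are
\begin{gather}
a_{(3m-1|3n)}=a_{(3m-3|3n+2)}=A^+_{m,n},\qquad a_{(3m-2|3n+1)}=A^-_{m,n},\label{zhou}\\
A^\pm_{m,n}=\frac{(6m+1)!!}{36^{m+n}2^{n+1}(m+n)(2m-1)!}
\Big(\frac{b_n}{6m\pm1}+\sum_{j=1}^n\frac{108^jb_{n-j}(m+n)!}{6\,(m+n-j+1)!}\Big),\notag
\end{gather}
where $b_n=2^n(6n+1)!!/(2n)!$.

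Put $\pd_k=k\,\pd/\pd p_k$, $\tilde p_k=p_k-c\,\delta_{k,3}$ and $\tau_0=c^{-1/24}Z(p;1/c)$. Then $\tau_0$ is a KdV tau-function in the times $p_k/k$. Its string and dilaton equations are
\begin{equation}\label{string}
\mathcal S\tau_0=0,\qquad \pd_3\tau_0=-3\pd_c\tau_0,\qquad
\mathcal S=\frac{p_1^2}2+\sum_{k\ge3,\ \mathrm{odd}}\tilde p_k\pd_{k-2}.
\end{equation}

\section{Main Theorems}

\subsection{Painlev\'e tau-functions}
Let $G$ be the Barnes function, and put
\[
C_n(m)=\frac{G(1+m+n)}{G(1+m)\Gamma(1+m)^n}\qquad(n\in\mathbb Z).
\]
These are polynomials: for $n\ge0$,
\[
C_n(m)=\prod_{j=1}^{n-1}(m+j)^{n-j},\qquad C_{-n}(m)=\prod_{j=0}^{n-1}(m-j)^{n-j}.
\]
In particular $C_n(m)=0$ if $m\in\mathbb Z_{\ge0}$ and $m+n<0$. With $\zeta$ as in the Introduction, define
\begin{align*}
\cZ_I(\nu)&=e^{-\zeta^2/103680+\nu\zeta/60}\,\zeta^{-1/60-\nu^2/2}\,\cB_I,\\
\cZ_{II}(m_1,m_2)&=t^{(m_1+m_2)^2/2}\,e^{(m_1-m_2)\zeta/12}\,\zeta^{-(m_1^2+m_2^2)/2}\,\cB_{II},\\
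\cZ_{IV}(m_1,m_2,m_3)&=e^{m_3t^2/2}\,t^{m_3(m_1+m_2)-m_1m_2}\,\cB_{IV}.
\end{align*}

\begin{thm}\label{main}
For all complex values of the parameters and all $\kappa\ne0$, the series
\begin{align*}
\tau_I&=\sum_{n\in\mathbb Z}\kappa^nC_n(\nu)\,\cZ_I(\nu+n),\\
\tau_{II}&=\sum_{n\in\mathbb Z}(-1)^{n(n-1)/2}\kappa^nC_n(m_1)C_{-n}(m_2)\,\cZ_{II}(m_1+n,m_2-n),\\
\tau_{IV}&=\sum_{n\in\mathbb Z}\kappa^nC_{-n}(m_1)C_{-n}(m_2)C_n(m_3)\,\cZ_{IV}(m_1-n,m_2-n,m_3+n)
\end{align*}
solve, respectively, \eqref{PI}, \eqref{PII} with $A=m_1+m_2$, and \eqref{PIV} with $A=m_1+m_3$, $B=m_2+m_3$. In each case the block is the only power series in $\zeta^{-1}$ (in $t^{-1}$ for Painlev\'e IV) with this property that has constant term $1$ and coefficients polynomial in the parameters.
\end{thm}

The two integration constants are $\kappa$ and, respectively, $\nu$, $m_1$, $m_3$. The ring containing these series is described in \S\ref{sec:red}. The first terms are
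\begin{align*}
\cB_I&=1+\frac{\nu(94\nu^2+17)}{2\zeta}+\cdots,\\
\cB_{II}&=1+\frac{(m_1-m_2)(4m_1^2-26m_1m_2+4m_2^2+1)}{6\zeta}+\cdots,\\
\cB_{IV}&=1+\frac{b\,(bm_3-m_3^2-m_1m_2)+4m_1m_2m_3}{2t^2}+\cdots.
\end{align*}

\subsection{The rank two irregular block}
Let $\Lambda=(\Lambda_2,\Lambda_3,\Lambda_4)$ with $\Lambda_4\ne0$, and set $\Lambda_n=0$ for $n>4$. Let $M_\Lambda$ be the Virasoro module induced from $L_nv_0=\Lambda_nv_0$, $n\ge2$. Nagoya \cite[\S2]{N1} proved that for given $h,\gamma$ there is a unique series
\[
\Phi=z^{\gamma_0}e^{\gamma_1/z+\gamma/z^2}\sum_{k\ge0}v_kz^k,\qquad v_k\in M_\Lambda,
\]
such that
\begin{equation}\label{vo}
L_n\Phi=\big(\Lambda_n+2\gamma\delta_{n,2}+z^{n+1}\pd_z+(n+1)hz^n\big)\Phi\qquad(n\ge2).
\end{equation}
Moreover, the Poincar\'e--Birkhoff--Witt coordinates of $v_k$ are polynomial in $h,\gamma,\Lambda_2,\Lambda_3,\Lambda_4^{\pm1}$.

Let $\langle0|$ be the functional on $M_\Lambda$ with $\langle0|v_0\rangle=1$ and $\langle0|L_n=0$ for $n\le1$. The rank two block is $\sum_k\langle0|v_k\rangle z^k$.

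\begin{thm}\label{jack}
Let $\theta\notin\mathbb Q_{\le0}$, let the central charge be $1-6(1-\theta)^2/\theta$, and put
\[
\Lambda=\Big(\frac{1-\theta-2m_3}{2\theta},\,0,\,\frac1{4\theta}\Big),\quad
h=\frac{(m_1-m_2)^2-(1-\theta)^2}{4\theta},\quad \gamma=-\frac b{4\theta},
\]
where $b=m_1+m_2+\theta-1$. Then the rank two block at $z=1/t$ is the $\theta$-version of \eqref{BIV}.
\end{thm}

\section{Derivation of the Explicit Formulas}

\subsection{The block for Painlev\'e IV}
In this subsection $\theta>0$ is arbitrary, and the notation is that of \S\ref{sec:jack}.

\begin{lem}\label{heat}
Let $F_\beta(x)=\prod_{i=1}^Nx_i^b\cdot P_\beta(x_1^{-1},\dots,x_N^{-1})$, where $b\in\mathbb C$. Then
\[
\av{F_\beta(t+y)}^G_{N,1}=t^{bN}\sum_{\mu\supset\beta}(-b)_{\mu/\beta}\,[\theta N]_\mu\,d^{(2)}_{\mu/\beta}\,t^{-|\mu|}.
\]
\end{lem}

\begin{proof}
Put $\mathcal E=\sum_i\pd_{x_i}$ and
\begin{gather*}
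\mathcal L=\sum_i\pd_{x_i}^2+\sum_{i\ne j}\frac{2\theta}{x_i-x_j}\pd_{x_i},\\
\mathcal D=\sum_i\Big(\frac{x_i^2}2\pd_{x_i}^2+x_i\pd_{x_i}\Big)+\sum_{i\ne j}\frac{\theta x_i^2}{x_i-x_j}\pd_{x_i}.
\end{gather*}
For a homogeneous symmetric polynomial $F$ of degree $k$, integration by parts gives $k\av F^G_{N,1}=\av{\mathcal LF}^G_{N,1}$. Since $\mathcal L$ commutes with simultaneous translation of the variables,
\[
\av{F_\beta(t+y)}^G_{N,1}=(e^{\mathcal L/2}F_\beta)(t,\dots,t).
\]

The function $F_\beta$ is an eigenfunction of $\mathcal D$ with eigenvalue
\[
\sum_{i=1}^N\Big(\tfrac12(b-\beta_i)(b-\beta_i+1)+\theta(i-1)(b-\beta_i)\Big).
\]
Indeed, for large integers $b$ it is the Jack polynomial with parts $b-\beta_i$, and the assertion is polynomial in $b$. Adding the box $(i,j)$ to $\beta$ increases the eigenvalue by $-b+j-1-\theta(i-1)$.

We may assume that $b$ is generic. Let $\mathcal C F_\beta=(-b)_\beta F_\beta$ and $p_{-k}=\sum_ix_i^{-k}$. Multiplication by $p_{-1}$ adds one box, so $\mathcal Cp_{-1}\mathcal C^{-1}=[\mathcal D,p_{-1}]$. Direct computation gives
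\[
[\mathcal D,p_{-1}]=-\mathcal E,\qquad [[\mathcal D,p_{-1}],p_{-1}]=p_{-2},\qquad [[\mathcal D,\mathcal E],\mathcal E]=\mathcal L.
\]
Since $\mathcal C$ commutes with $\mathcal D$, it follows that $\mathcal L=\mathcal Cp_{-2}\mathcal C^{-1}$. Therefore
\[
e^{\mathcal L/2}F_\beta=\sum_\mu(-b)_{\mu/\beta}\,d^{(2)}_{\mu/\beta}F_\mu.
\]
Finally $F_\mu(t,\dots,t)=[\theta N]_\mu t^{bN-|\mu|}$.
\end{proof}

\begin{prop}\label{pIV}
Let $m_1=\theta N_1$, $m_2=a+1+\theta(N_1-1)$ and $m_3=\theta N_2$. Then
\[
\cB_{IV}=\av{\prod_ie^{-u_i^2/2t^2}\prod_j\Big(1+\frac{y_j}t\Big)^a\prod_{i,j}\Big(1+\frac{y_j}t+\frac{u_i}{t^2}\Big)^{2\theta}},
\]
where $u$ is averaged by $\av\cdot^L_{N_1,a}$ and $y$ by $\av\cdot^G_{N_2,1}$.
\end{prop}

\begin{proof}
Here $b=a+2\theta N_1$. With $x_i=-u_i/t$, the integrand equals
\[
\sum_{\alpha,\beta}g_{\alpha\beta}\;e^{-p_2(x)/2}P_\alpha(x)\;t^{-bN_2}F_\beta(t+y).
\]
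The $x$-factor has average $U_\alpha$ by \eqref{lag}. The $y$-factor has average $V_\beta$ by Lemma \ref{heat}.
\end{proof}

\subsection{The block for Painlev\'e II}

\begin{prop}\label{pII}
Average $u$ by $\av\cdot^G_{N_1,\zeta}$ and $v$ by $\av\cdot^G_{N_2,-\zeta}$. Then
\[
\cB_{II}(N_1,N_2)=\av{e^{\zeta(p_3(u)-p_3(v))/3}\prod_{i,j}(1-u_i-v_j)^2}.
\]
\end{prop}

\begin{proof}
We have $1-u-v=(1-u)(1-v)\big(1-\frac u{1-u}\cdot\frac v{1-v}\big)$. Hence \eqref{g} and \eqref{bin2} give
\[
\prod_{i,j}(1-u_i-v_j)^2=\sum_{\alpha,\beta,\sigma,\rho}g_{\alpha\beta}\,[-2N_2]_{\sigma/\alpha}\,[-2N_1]_{\rho/\beta}\,s_\sigma(u)s_\rho(v).
\]
Apply \eqref{ribbon} with $r=3$, and then \eqref{gue}, to each set of variables.
\end{proof}

A term of $W_\alpha$ has degree at most $-|\lambda|/6$ in $\zeta$. So each coefficient of \eqref{BII} is a finite sum.

\subsection{The block for Painlev\'e I}

\begin{prop}\label{pI}
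Let $w_i=(1+v_i)/(1-v_i)$ and $\hat p_k=\frac\zeta{16}\delta_{k,5}+2\sum_{i=1}^Nw_i^k$. Then
\[
\cB_I(N)=\av{\frac{Z(\hat p;16/\zeta)}{\prod_{i,j=1}^N(1-v_iv_j)}\exp\Big(\zeta\sum_k\frac{q_k}kp_k(v)\Big)}^G_{N,\zeta}.
\]
\end{prop}

\begin{proof}
The branching rule gives
\[
s_\lambda(\hat p)=\sum_\sigma(\zeta/16)^{|\lambda/\sigma|/5}d^{(5)}_{\lambda/\sigma}\,s_\sigma(w,w).
\]
Write $w=1+2v/(1-v)$. Apply \eqref{bin1} with $M=2N$, and then \eqref{bin2} with $m=0$. The result is
\[
Z(\hat p;16/\zeta)=\sum_\alpha X_\alpha\,s_\alpha(v,v).
\]
Now use \eqref{Gamma}. The average of $s_\rho(v)$ times the exponential is $Y_\rho$ by \eqref{gue}.
\end{proof}

The terms of $X_\alpha$ and $Y_\rho$ have degrees at most $-2|\lambda|/15$ and $-|\mu|/6$ in $\zeta$. Also $\Gamma_{\alpha\rho}=0$ unless $|\alpha|\le|\rho|$. So each coefficient of \eqref{BI} is a finite sum.

\section{Verification of the Equations}

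\subsection{Reduction to special parameters}\label{sec:red}
Divide each series in Theorem \ref{main} by the prefactor of its $n=0$ term. The quotient lies in $1+\epsilon\,\mathbb C[E^{\pm1}][[\epsilon]]$, where $(\epsilon,E)$ is, respectively,
\[
(\zeta^{-1/2},\ \kappa e^{\zeta/60}\zeta^{-\nu}),\quad
(\zeta^{-1},\ \kappa e^{\zeta/6}\zeta^{m_2-m_1}),\quad
(t^{-1},\ \kappa e^{t^2/2}t^{2(m_1+m_2-m_3)}).
\]
Indeed, the $n$-th term is divisible by $\epsilon^{n^2}$. Thus $H$ is a well-defined series in decreasing powers of $t$, whose coefficients are Laurent polynomials in $E$.

In the equation for $H$, the coefficient of each monomial $E^nt^k$ is polynomial in the parameters. It is therefore enough to treat a Zariski dense set of parameters. In doing so we may multiply $\tau$ and $\kappa$ by nonzero constants. We may also clear denominators and check the resulting homogeneous equation for $\tau$.

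\subsection{Checking Painlev\'e IV}
Let $a>0$. Expand $\int(\pm x)^ax^ke^{tx-x^2/2}dx$ at $x=-u/t$ and at $x=t+y$. This gives formal solutions $f_0,f_1$ of $f''=tf'+(a+1)f$ with
\[
f_0^{(k)}=t^{-a-1}\av{(-u/t)^ke^{-u^2/2t^2}}^L_{1,a},\qquad
f_1^{(k)}=e^{t^2/2}\av{(t+y)^{a+k}}^G_{1,1}.
\]
Heine's formula writes $D_N(f_0+\kappa f_1)$ as $1/N!$ times the $N$-fold integral of $\Delta(x)^2$. Group its terms by the numbers $N_1,N_2$ of variables of the two kinds. Proposition \ref{pIV}, together with the normalizing constants of the two ensembles, gives
\[
D_N(f_0+\kappa f_1)=\sum_{N_1+N_2=N}\kappa^{N_2}\,
\frac{G(1+N_1)G(1+N_1+a)G(1+N_2)}{G(1+a)\Gamma(1+a)^{N_1}}\,\cZ_{IV}(N_1,N_1+a,N_2).
\]
Take $m_1,m_3\in\mathbb Z_{\ge0}$, $m_2=m_1+a$ and $N=m_1+m_3$. Then only $-m_3\le n\le m_1$ contributes to $\tau_{IV}$. Up to rescaling $\tau$ and $\kappa$, it equals the sum above. So $\tau_{IV}$ solves \eqref{PIV}, and these parameters are Zariski dense.

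\subsection{Checking Painlev\'e II}
For $x=\pm\sqrt t\,(1-2u)$ one has
\[
tx-\frac{x^3}3=\pm\zeta\Big(\frac1{12}-\frac{u^2}2+\frac{u^3}3\Big).
\]
Hence $f''=tf$ has formal solutions $f_\pm$ with
\[
f_\pm^{(k)}=t^{-1/4}e^{\pm\zeta/12}\av{x^ke^{\pm\zeta u^3/3}}^G_{1,\pm\zeta}.
\]
With $N_1$ variables $u$ of the first kind, $N_2$ variables $v$ of the second, and $N=N_1+N_2$,
\[
\Delta(x)^2=(4t)^{N(N-1)/2}\Delta(u)^2\Delta(v)^2\prod_{i,j}(1-u_i-v_j)^2.
\]
By Heine's formula and Proposition \ref{pII}, $D_N(\kappa f_++f_-)$ is a nonzero constant times
\[
\sum_{N_1+N_2=N}(-1)^{N_2(N_2-1)/2}\kappa^{N_1}G(1+N_1)G(1+N_2)\,\cZ_{II}(N_1,N_2).
\]
For $m_1,m_2\in\mathbb Z_{\ge0}$ and $N=m_1+m_2$, this is $\tau_{II}$ up to rescaling $\tau$ and $\kappa$. This proves \eqref{PII}.

\subsection{Checking Painlev\'e I}
Put $\xi(z)=\sum_{k\ \mathrm{odd}}\tilde p_kz^k/k$. For a finite set $J$ of indices, put
\[
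\Pi_J=\prod_{i<j\in J}\Big(\frac{z_i-z_j}{z_i+z_j}\Big)^2,\qquad
\hat\tau=\tau_0\Big(p_k+2\sum_{i\in J}z_i^{-k}\Big),
\]
and $T_J=\Pi_J\,e^{-2\sum_{i\in J}\xi(z_i)}\,\hat\tau$. The shift makes sense because each coefficient of $\tau_0$ in $c^{-1}$ is a polynomial.

\begin{lem}\label{soliton}
Let $\mathsf D_k$ be the Hirota derivative corresponding to $\pd_k$. Then
\begin{gather*}
\pd_3T_J=-3\pd_cT_J,\qquad \mathcal ST_J=\sum_{i\in J}z_i\pd_{z_i}(z_i^{-2}T_J),\\
\sum_{J\sqcup K=\{1,\dots,N\}}(\mathsf D_1^4-4\mathsf D_1\mathsf D_3)\,T_J\cdot T_K=0.
\end{gather*}
\end{lem}

\begin{proof}
The first identity is immediate from \eqref{string}.

For the second, let $R=\sum_iz_i^{-1}$ and $\delta=\sum_iz_i^{-1}\pd_{z_i}$. The string equation at the shifted times reads
\[
\mathcal S\hat\tau=(\delta-2p_1R-2R^2)\hat\tau.
\]
Moving $\mathcal S$ past the exponential adds $-2\sum_i\sum_{k\ge3}\tilde p_kz_i^{k-2}$. Together with $-2p_1R$, this is $\delta(-2\sum_i\xi(z_i))$. Also $-2R^2=\delta\log\Pi_J-2\sum_iz_i^{-2}$. Hence $\mathcal ST_J=(\delta-2\sum_iz_i^{-2})T_J$, as required.

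For the third, let
\[
\mathcal X(z)=e^{-2\xi(z)}\exp\Big(2\sum_{k\ \mathrm{odd}}z^{-k}\pd_k/k\Big).
\]
Up to a scalar this is the KdV vertex operator, and $1+\epsilon\mathcal X(z)$ preserves the bilinear equations of the hierarchy \cite{MJD}. Apply the first of those equations to
\[
\prod_i\big(1+\epsilon_i\mathcal X(z_i)\big)\tau_0=\sum_JT_J\prod_{i\in J}\epsilon_i,
\]
and take the coefficient of $\epsilon_1\cdots\epsilon_N$.
\end{proof}

Now set $p_1=x$, $p_5=4$, and all other $p_k=0$. Put
\[
c=4r^2,\qquad t=-\frac{c^2}{24},\qquad \zeta=64r^5,\qquad z_i=r\,\frac{1-v_i}{1+v_i}.
\]
This agrees with $\zeta=2(-24t)^{5/4}$. We have
\begin{gather*}
\frac{z_i-z_j}{z_i+z_j}=\frac{v_j-v_i}{1-v_iv_j},\qquad \frac{dz}z=\frac{-2\,dv}{1-v^2},\\
-2\xi(z)+2xz=\frac\zeta{60}-\zeta\int_0^v\frac{u(1-u)^2}{(1+u)^6}\,du
=\frac\zeta{60}-\frac{\zeta v^2}2+\zeta\sum_k\frac{q_k}kv^k.
\end{gather*}
Since $Z(p_k;\hbar)=Z(r^kp_k;r^{-3}\hbar)$, at $x=0$ we also have $\hat\tau=c^{-1/24}Z(\hat p;16/\zeta)$. Define
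\[
\mathcal T(x,c)=\sum_{N\ge0}\frac{\kappa^N}{N!}\int T_{\{1,\dots,N\}}\prod_{i=1}^N\frac{dv_i}{\sqrt{2\pi}\,(1-v_i^2)}.
\]
Here the integrand is expanded in $x$ and $v$, and integrated term by term against $e^{-\zeta\sum v_i^2/2}$.

To see that this is well defined, give $r$ weight $1$ and each $v_i$ weight $-5/2$. Each coefficient of $x^j$ then has only finitely many monomials above any given weight, because $\zeta v^k$ has negative weight for $k\ge3$. Each term is an ordinary Gaussian integral. So the integral commutes with differentiation in $x$ and $c$, and it kills expressions $z_i\pd_{z_i}(\cdots)$.

The operators $\pd_c$ at fixed $z$ and at fixed $v$ differ by such expressions. Lemma \ref{soliton} therefore gives, for $F=\log\mathcal T$ as a power series in $\kappa$,
\[
cF_x+12F_c=\frac{x^2}2,\qquad F_{xxxx}+6F_{xx}^2+12F_{xc}=0.
\]
Substitute $F=f+x^2c/24-xc^3/432+c^5/25920$. The equations become
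\[
f_x=-\frac{12}cf_c,\qquad f_{xxxx}+6f_{xx}^2+x-\frac{c^2}{24}=0.
\]
The first says that $\pd_x^kf=\pd_t^kf$ for all $k$. The second then shows that $e^f|_{x=0}$ solves \eqref{PI}.

Finally, $c^5/25920=\zeta^2/103680$. By Proposition \ref{pI}, $e^f|_{x=0}$ is a nonzero constant times
\[
\sum_{N\ge0}\kappa^NG(1+N)\,\cZ_I(N).
\]
For every $\nu\in\mathbb Z_{\ge0}$, this is $\tau_I$ up to rescaling $\tau$ and $\kappa$. By \S\ref{sec:red}, equation \eqref{PI} holds for all $\nu$.

\subsection{Uniqueness}
Suppose a second block also gives solutions. Set $\nu=0$, $m_1=0$ or $m_3=0$, respectively, and keep the other parameters generic. Both Fourier series then run over $n\ge0$. Differentiating \eqref{PII} or \eqref{PIV} and cancelling $H''$ gives an equation of third order, like \eqref{PI}.

Let $\kappa^n\varphi$ be the lowest nonzero term in the difference of the two series $H$. It satisfies a linear equation
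\[
\varphi'''=\omega^2(1+o(1))\varphi'+\varrho\varphi,
\]
where $(\omega,\varrho)=(\zeta'/60,0)$, $(2\sqrt t,-2)$ or $(t,-t)$. Its leading term is a multiple of $e^{n\int\omega}t^k$.

If $n=0$, then $k<-1$, whereas the equation forces $k=0$, $1/2$ or $1$, respectively. If $n\ge1$, the equation forces $n^3=n$, so $n=1$. The characteristic root $\omega$ is simple, so $\varphi$ is then proportional to the coefficient of $\kappa$ in $H$. This is impossible, because that coefficient has the same leading term for both solutions.

Thus the two blocks agree at all the shifted parameters. These are Zariski dense, and Theorem \ref{main} is proved. \qed

\subsection{Checking the Virasoro relations}
We now prove Theorem \ref{jack}. By polynomiality we may take the parameters of Proposition \ref{pIV}, with $a>1$. Assume first that $\theta>0$.

On $\mathbb C[p_1,p_2,\dots]$ put $J_0=N_2$ and, for $k>0$, $J_k=p_k$ and $J_{-k}=(\pd_k-\delta_{k,2})/2\theta$. The free field operators
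\[
L_n=\theta\sum_{i+j=-n}:\!J_iJ_j\!:+\,(1-\theta)(1-n)J_{-n}
\]
have the stated central charge, and $L_n1=\Lambda_n$ for $n\ge2$. For $k\ge1$, the operator $L_{2-k}$ is $-p_k$ plus operators of lower degree. So this module is $M_\Lambda$, with $v_0=1$.

Let $\mathsf w(y)$ be the density of $\av\cdot^G_{N_2,1}$, and evaluate at $p_k=\sum_jy_j^k$. For $n\le1$,
\[
\mathsf w\,L_nF=\sum_j\pd_{y_j}(y_j^{1-n}\mathsf wF).
\]
Hence $\langle0|=\av\cdot^G_{N_2,1}$.

Take points $x_0=t,x_1,\dots,x_{N_1}$ with charges $e_0=a/2\theta$ and $e_i=1$ for $i\ge1$. Put
\[
\Psi=\prod_{i<j}|x_i-x_j|^{2\theta e_ie_j}\prod_ix_i^{2\theta e_iN_2}
\exp\Big(-\frac{e_ix_i^2}2-2\theta e_i\sum_{k\ge1}\frac{p_k}{kx_i^k}\Big).
\]
Then $J_{-k}\Psi=-(\sum_ie_ix_i^{-k}+\delta_{k,2}/2\theta)\Psi$ for $k>0$. Substituting this in $L_n$ gives, for $n\ge2$,
\[
L_n\Psi=\Big(\Lambda_n-\delta_{n,2}\sum_ie_i-\sum_i\big(x_i^{1-n}\pd_{x_i}+(1-n)h_ix_i^{-n}\big)\Big)\Psi,
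\]
where $h_i=\theta e_i^2+(1-\theta)e_i$. Here $h_0=h$ and $\sum_ie_i=-2\gamma$. For $i\ge1$ we have $h_i=1$, so the $i$-th term is a total derivative.

Integrate $t^{2h}\Psi$ over $x_1,\dots,x_{N_1}>t$, put $x_i=t+u_i/t$, and expand in $z=1/t$. After normalization the result has the form of $\Phi$ and satisfies \eqref{vo}. By uniqueness it is $\Phi$. Applying $\langle0|$ to its power series part and changing $y$ to $-y$ gives exactly the average in Proposition \ref{pIV}.

The normalized averages of polynomials are rational in $\theta$, without poles outside $\mathbb Q_{\le0}$. So the identities used here hold for all $\theta\notin\mathbb Q_{\le0}$, and uniqueness applies at each such value. This proves Theorem \ref{jack}. \qed

\end{document}
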